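# Arnold's diffusion for every coupling in nearly integrable isochronous Hamiltonian systems

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider $n$ harmonic oscillators coupled to a pendulum through $\mu(1-\cos q)f(\varphi)$. We prove that two whiskered tori are joined by a heteroclinic orbit exactly when the energy and the linear first integrals allow it. This holds for every smooth $f$, every nonresonant frequency vector, and every coupling below an absolute threshold. The diffusion time is $O(\mu^{-1}|\log\mu|)$. We also prove, with no smallness assumption, that the separatrices of $\ddot q=a(t)\sin q$ split whenever the positive coefficient $a$ is not constant.

Keywords: Arnold's diffusion, shadowing theorem, splitting of separatrices, heteroclinic orbits, rigidity.

## 1 Introduction

This paper concerns the isochronous Hamiltonians
$$\mathcal H_\mu=\omega\cdot I+\frac{p^2}{2}+(\cos q-1)+\mu(1-\cos q)f(\varphi),\tag{1.1}$$
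where $(\varphi,q)\in\mathbf T^n\times\mathbf T$ and $(I,p)\in\mathbf R^n\times\mathbf R$. The function $f=\sum f_me^{im\cdot\varphi}$ is real and $C^\infty$, normalized by $\sum|f_m|\le1$. Our only hypothesis is

- $(H)$ $\ \omega\cdot m\neq0$ for all $m\in\mathbf Z^n\setminus\{0\}$.

The tori $\mathcal T_{I_0}=\{I=I_0,\ q=p=0\}$ are invariant. Following Arnold [A], one asks which of them are connected, and in what time. Put
$$V=\operatorname{span}_{\mathbf R}\{m: f_m\ne0\},\qquad E=V\cap\omega^\perp .$$
Since $\dot I\in V$ and the energy is conserved, an orbit from $\mathcal T_{I_0}$ to $\mathcal T_{I_0'}$ can exist only if $I_0'-I_0\in E$.

Berti and Bolle [BB1, Theorem 2.3] constructed such orbits under two hypotheses: $\omega$ is Diophantine, and the homoclinic function has a quantitatively isolated minimum (their "splitting condition"). They verified the second hypothesis in two cases.

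1. The Poincaré–Melnikov primitive $\Gamma$ has a proper extremum and $\mu$ is small in terms of $f$ and $\omega$. The diffusion time is then $O(\mu^{-1}|\log\mu|)$.
2. There are three time scales, the fast frequency is $\varepsilon^{-1/2}$, $\mu\varepsilon^{-3/2}$ is small, and certain harmonics of $f$ are nondegenerate. This case is refined in [BB2].

We remove both hypotheses (Theorem 2.1). **There is an absolute constant $\mu_0>0$ such that, for all $f$ and $\omega$ as above and all $0<\mu\le\mu_0$, the necessary condition $I_0'-I_0\in E$ is sufficient.** Moreover the time needed to pass between the $\eta$-neighbourhoods of the two tori satisfies
$$T_d\le C\Big(1+\frac{|I_0'-I_0|}{\mu}\Big)|\log\mu|+C|\log\eta|,\qquad C=C(f,\omega).\tag{1.2}$$

The time $\mu^{-1}|\log\mu|$ was also reached for non-isochronous systems in [BBB], assuming a nondegenerate minimum of $\Gamma$, and was shown there to be optimal for those systems. In the a priori unstable setting, diffusion is known for generic perturbations [CY, T, CL] and for all nontrivial perturbations with two independent harmonics [DS]. For fast periodic forcing of fixed size, the splitting is governed by a Stokes constant whose nonvanishing is a separate problem [BFGS, BSM]. Gulkanov [Gu] recently allowed a fast term of order one in a three time scale system, the rest of the forcing being a high power of the small parameter. As far as we know, no earlier result covers all $f$, or gives a threshold for diffusion independent of $\omega$.

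Two obstacles arise. First, $\Gamma$ may be completely degenerate. If $\Gamma$ is proportional to $\cos(\varphi_1+\sin\varphi_2)$ and $\omega_1>|\omega_2|$, then every single passage along the separatrix changes $I$ by zero at first order. Second, if $\omega$ has large components and $\mu$ is fixed, $\Gamma$ need not describe the splitting at all.

We therefore do not measure the splitting. We show that it never vanishes (Theorem 3.1), which excludes for the pendulum the continuum of heteroclinics that "gap conditions" are designed to rule out [MR]. We then use solutions with up to three bumps as building blocks. If they fail to produce diffusion, their actions are constant in some direction $v\in E$. This yields an analytic identity, which we continue to fast rotations of the pendulum, where it forces $v=0$.

The finite-dimensional reduction and the gluing scheme come from [BB1]. Opposing drift to a rigid alternative is in the spirit of [GT]. Reading normal form data from the actions of long orbits is an idea from length spectrum rigidity [DKL, O]. The local integrals of Section 5 extend normal forms of Moser [Mo] and Gallavotti [Ga]. Complex analysis was used to exclude saddle connections of entire maps by Ushiki [U].

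Section 2 deduces the main theorem from Proposition 2.1. Section 3 proves the splitting. Sections 4 and 5 prove Proposition 2.1. Section 6 discusses three time scales and what remains open. Two lemmas are proved in the Appendix.

## 2 The shadowing theorem

Put $a=1-\mu f$. Along a solution $\varphi=A+\omega t$ and
$$\ddot q=a(A+\omega t)\sin q,\qquad \dot I=-\mu(1-\cos q)\nabla f(A+\omega t).\tag{2.1}$$
The Lagrangian is $\dot q^2/2+a(1-\cos q)$. We write $\partial_v$ for the derivative in $A$ or $\varphi$ along $v$. We assume $E\ne\{0\}$, since otherwise there is nothing to prove. The constant $\mu_0$ will be decreased finitely many times, always to an absolute constant.

### 2.1 The $k$-bump pseudo-homoclinic solutions

We recall the reduction of [BB1, Lemmas 2.1–2.6]. Its contraction arguments use only the smallness of $\sup|\mu f|$, so they also allow complex $\mu$. There are constants $\mu_0,L,c>0$ such that the following objects exist for $|\mu|\le2\mu_0$ and depend smoothly on the parameters.

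- For each $\theta$ there is, near the separatrix, a unique solution $q^u$ on $(-\infty,\theta]$ going from $0$ to $\pi$, and a unique solution $q^s$ on $[\theta,\infty)$ going from $\pi$ to $2\pi$. Both converge exponentially. Their velocities $p_u,p_s$ at time $\theta$ and the sum $G$ of their actions are functions of $A+\omega\theta$.
- If $T=\theta'-\theta\ge L$, there is a locally unique solution $q^T$ going from $\pi$ at time $\theta$ to $3\pi$ at time $\theta'$. It is $O(e^{-cT})$-close in $C^1$ to $q^s$ on the first half of the interval and to $2\pi+q^u$ on the second. Let $R(A,\theta,\theta')$ be its action minus the actions of these two solutions.

The concatenation with $k$ bumps, at times with $\theta_{i+1}-\theta_i\ge L$, has action
$$F^k(A,\theta)=\sum_{i=1}^kG(A+\omega\theta_i)+\sum_{i=1}^{k-1}R(A,\theta_i,\theta_{i+1}).\tag{2.2}$$
If $\nabla_\theta F^k=0$, it is a true solution and $I(+\infty)-I(-\infty)=\nabla_AF^k$. The first variation formula gives
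$$\partial_\omega G=\tfrac12(p_s^2-p_u^2),\qquad\partial_\theta R=\tfrac12\big(\dot q^T(\theta)^2-p_s^2\big),\qquad\partial_{\theta'}R=\tfrac12\big(p_u^2-\dot q^T(\theta')^2\big),$$
and $\nabla_AR$ is the corresponding difference of integrals of $\dot I$.

For real $\mu\le\mu_0$, the unstable and stable manifolds are at each time graphs over $[0,\pi]$ and $[\pi,2\pi]$. This follows from the local invariant manifold theorem and Gronwall's lemma, uniformly in $\omega$. So a solution crossing $\pi$ goes directly on to cross $2\pi$ if and only if its velocity exceeds $p_s$, and likewise in the past with $p_u$. Hence
$$|R|+|\nabla R|\le Ce^{-cT},\qquad\partial_\theta R>0>\partial_{\theta'}R,\qquad\partial_\theta\partial_{\theta'}R\ne0.\tag{2.3}$$
The last property holds because $\theta'$ is a differentiable function of $\theta$ and $\dot q^T(\theta)$.

Now let $\mu\to0$. With $q_0(t)=4\arctan e^t$, we have $\nabla G=-\mu\nabla\Gamma+O(\mu^2)$, where
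$$\Gamma(A)=\int_{\mathbf R}(1-\cos q_0(t))f(A+\omega t)\,dt,\qquad\Gamma_m=\frac{2\pi\,m\cdot\omega}{\sinh(\pi\,m\cdot\omega/2)}f_m .$$
Thus $\Gamma$ has the same harmonics as $f$. Also $\Gamma$ and its derivatives are analytic along lines of direction $\omega$, in a strip of uniform width.

Cauchy's inequality in $\mu$ gives $\nabla R=\nabla R|_{\mu=0}+O(\mu e^{-cT})$. For $\mu=0$, $-\partial_TR$ is the energy of $q^T$, which is $32e^{-T}(1+o(1))$. Put $\ell=\log(32/\mu)$. If $\mu\to0$ and $\omega\ell\to\Lambda$ in $\mathbf T^n$, the gradient of $\mu^{-1}F^k\big(A,(\theta_i+(i-1)\ell)_i\big)$ therefore converges locally uniformly to the gradient of
$$-\sum_{i=1}^k\Gamma\big(A+(i-1)\Lambda+\omega\theta_i\big)+\sum_{i=1}^{k-1}e^{\theta_i-\theta_{i+1}}.\tag{2.4}$$

We call (2.2) a *true chain* and (2.4) a *limit chain*, and treat them together. For a limit chain we write $F^k$ for (2.4), with $G=-\Gamma$ and $R=e^{-T}$. For a true chain we set $\Lambda=0$. In both cases (2.3) holds, $\nabla_AF^k\in V$ and $\partial_\omega F^k=\sum_i\partial_{\theta_i}F^k$. In particular $\nabla_AF^k\in E$ wherever $\nabla_\theta F^k=0$.

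### 2.2 The diffusion orbit

**Definition 2.1.** Let $k\le3$, and let $\theta^0$ be an isolated critical point and a local extremum of $F^k(A_0,\cdot)$. We call $(A_0,\theta^0)$ a *cluster* with *jet* $(b,H)$, where $b\in E$ and $H$ is a symmetric operator on $E$, if
$$\nabla_AF^k(A_0+x,\theta)=b+Hx+o(|x|)$$
as $(x,\theta)\to(0,\theta^0)$ with $x\in E$ and $\nabla_\theta F^k(A_0+x,\theta)=0$.

**Proposition 2.1.** *Consider a true chain with $0<\mu\le\mu_0$, or any limit chain. There are no $v\in E\setminus\{0\}$ and $\xi\in E$ for which one of the following holds:*

- *(a) $b\cdot v\le0$ for all clusters;*
- *(b) $Hv\cdot v+b\cdot\xi=0$ for all clusters.*

**Lemma 2.1.** *Each such chain has finitely many clusters and weights $w_l>0$ such that $\sum w_l=1$, $\sum w_lb_l=0$, and $H=\sum w_lH_l$ is invertible.*

*Proof.* Since (a) is excluded, finitely many $b_l$ generate $E$ as a convex cone. Enlarge this family so that its jets span the linear span $\mathcal S$ of all jets. The positive weights form a nonempty open subset of the space $\{w:\sum w_lb_l=0\}$. If the lemma fails, every element of $\mathcal S_0=\{H:(0,H)\in\mathcal S\}$ is therefore singular.

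Take $H_0\in\mathcal S_0$ of maximal rank and $0\ne v\in\ker H_0$. Then $Hv\cdot v=0$ on $\mathcal S_0$, since otherwise $H_0+tH$ has larger rank for small $t\ne0$. So the linear form $(b,H)\mapsto Hv\cdot v$ on $\mathcal S$ depends only on $b$. This is (b). ∎

**Theorem 2.1.** *There is an absolute constant $\mu_0>0$ with the following property. Assume $(H)$, and let $f\in C^\infty(\mathbf T^n)$ with $\sum|f_m|\le1$. For $0<\mu\le\mu_0$, two distinct tori $\mathcal T_{I_0}$ and $\mathcal T_{I_0'}$ are connected by a heteroclinic orbit of (1.1) if and only if $I_0'-I_0\in E$. The orbit can be chosen so that (1.2) holds for all $0<\eta<1$.*

*Proof.* **1st step: a degree argument.** Fix a chain and the clusters $(A_l,\theta^l)$ of Lemma 2.1. Write $F_l(x,\theta)=F^{k_l}(A_l+x,\theta)$ for $x\in E$. Take closed balls $B_l$ around $\theta^l$ containing no other critical point of $F_l(0,\cdot)$, and $\delta>0$ with $|Hx|\ge5\delta|x|$. By Definition 2.1 and compactness, there are $\rho>0$ and $0<\epsilon\le\delta\rho$ such that
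$$|x|\le\rho,\ \theta\in B_l,\ |\nabla_\theta F_l|\le\epsilon\quad\Longrightarrow\quad\theta\notin\partial B_l,\ \ |\nabla_xF_l-b_l-H_lx|\le\delta\rho.\tag{2.5}$$

Given $N$, form a list $(l(\nu))_\nu$ in which each $l$ occurs $\lfloor Nw_l\rfloor$ times. Put $\Phi_0=\sum_\nu F_{l(\nu)}(x,\theta^{(\nu)})$ on $\{|x|\le\rho\}\times\prod_\nu B_{l(\nu)}$. Suppose that a $C^1$ function $\Phi$ satisfies
$$|\nabla_{\theta^{(\nu)}}(\Phi-\Phi_0)|\le\epsilon\ \text{ for all }\nu,\qquad|\nabla_x(\Phi-\Phi_0)|\le N\epsilon.\tag{2.6}$$
We claim that the system $\nabla_\theta\Phi=0$, $\nabla_x\Phi=d$ has a solution whenever $N\ge N_0$, $d\in E$ and $|d|\le N\delta\rho$.

Join $(\nabla_x\Phi-d,\nabla_\theta\Phi)$ linearly to $(NHx,\nabla_\theta\Phi_0)$. At a zero of this homotopy, (2.5) applies to each $\theta^{(\nu)}$. Hence no $\theta^{(\nu)}$ lies on the boundary, and
$$|\nabla_x\Phi-d-NHx|\le3N\delta\rho+O(1)<5N\delta\rho .$$
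This excludes $|x|=\rho$. The final map has degree $\pm1$, because $H$ is invertible and the gradient has index $\pm1$ at an isolated critical point that is an extremum. The claim follows.

**2nd step: $\mu$ away from zero.** Take the true chain of some $\mu_*\in(0,\mu_0]$. By $(H)$, we can choose times $s_\nu$ with $\omega s_\nu$ as close to $A_{l(\nu)}$ as we wish, and with gaps that are large but bounded independently of $N$. Let $\Phi$ be the action (2.2) with $A=x$ and bumps at the times $s_\nu+\theta_i^{(\nu)}$. By (2.3), condition (2.6) holds for all $\mu$ in a neighbourhood of $\mu_*$ independent of $N$. Taking $d=I_0'-I_0$ gives the required orbit, with all its bumps in an interval of length $O(1+|I_0'-I_0|)$.

**3rd step: small $\mu$.** Take the limit chain of some $\Lambda$. Place the bumps at $s_\nu+(i-1)\ell+\theta_i^{(\nu)}$, with $\omega s_\nu$ close to $A_{l(\nu)}$ and $C\ell\le s_{\nu+1}-s_\nu\le2C\ell$ for a large $C$. Let $\Phi$ be the true action divided by $\mu$. By (2.3) and (2.4), condition (2.6) holds when $\mu$ is small and $\omega\ell$ is near $\Lambda$. Taking $d=(I_0'-I_0)/\mu$ gives the orbit, with its bumps in an interval of length $O\big((1+|I_0'-I_0|/\mu)\ell\big)$.

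By compactness of $\mathbf T^n$, the third step covers an interval $0<\mu\le\mu_1$ with uniform constants. By compactness of $[\mu_1,\mu_0]$, the second step covers the rest. Before the first bump and after the last, the orbit approaches the tori exponentially. This gives (1.2). ∎

## 3 Splitting of separatrices

The result of this section is not perturbative.

**Theorem 3.1.** *Let $a\in C^1(\mathbf R)$ be nonconstant, with $0<\inf a\le\sup a<\infty$. Among the increasing solutions of $\ddot q=a(t)\sin q$ that go from $0$ at $-\infty$ to $2\pi$ at $+\infty$, only finitely many cross $\pi$ in any bounded time interval.*

*Proof.* We keep time real and let $q=x+iy$ be complex:
$$\ddot x=a\cosh y\,\sin x,\qquad\ddot y=a\sinh y\,\cos x .$$
Let $\phi,\psi>0$ solve $\ddot\phi=a\phi$ and decay at $-\infty$ and $+\infty$ respectively. By the stable manifold theorem, the solutions tending to $0$ at $-\infty$ and those tending to $2\pi$ at $+\infty$ are
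$$q(t,\zeta)=\zeta\phi+O(\phi^3),\qquad q=2\pi-\zeta'\psi+O(\psi^3),$$
with holomorphic dependence on $\zeta,\zeta'\in\mathbf C$. Real parameters give real solutions. Imaginary parameters give $x\equiv0$ and $x\equiv2\pi$ respectively. Let $\mathbf H=\{\operatorname{Re}\zeta>0\}$.

**1st step.** *A solution cannot blow up at a time $t_1$ if $x$ tends monotonically to some $x_1\in(0,2\pi)$ as $t\uparrow t_1$.*

If $x_1\ne\pi$, then near $t_1$ the function $\ddot x$ has constant sign and $|\ddot y|\le C|\ddot x|$. Hence $|\dot y|\le C+C|\dot x|$, and $y$ is bounded. If $x_1=\pi$, then $\ddot y=-\kappa\sinh y$, where $\kappa=-a\cos x$ is bounded below by a positive constant and has bounded variation near $t_1$. Gronwall's lemma then bounds $\dot y^2/2+\kappa\cosh y$. In both cases the solution continues.

So for $\zeta\in\mathbf H$ the function $x$ is convex and increasing until it crosses $\pi$, at a time $T(\zeta)$. For $\zeta>0$, convexity shows that $\zeta\phi(T(\zeta))$ stays between two positive constants.

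**2nd step.** Let $\mathcal O\subset\mathbf H$ be the set of $\zeta$ for which the solution is global, $x$ is increasing, and $q\to2\pi$. Such a solution has $\zeta'\in\mathbf H$. Near each of its points, $\mathcal O$ is the zero set of a holomorphic function, namely the equation of the local stable manifold evaluated at a late time.

The set $\mathcal O$ is closed in $\mathbf H$. Indeed, let $\zeta_n\in\mathcal O$ tend to $\zeta\in\mathbf H$. For the limit solution, $x$ is nondecreasing and at most $2\pi$. By the first step and the equation, it exceeds $7\pi/4$ at some time $t_2$. For $t\ge t_2$, both $2\pi-x_n$ and $|y_n|$ satisfy $\ddot r\ge cr$ and tend to $0$. They therefore decay exponentially, uniformly in $n$, and $\zeta\in\mathcal O$.

Suppose that the theorem fails. Then $\mathcal O$ has an accumulation point in $\mathbf H$, so $\mathcal O=\mathbf H$. The same holds with time reversed. Thus $\zeta\mapsto\zeta'$ is an automorphism of $\mathbf H$. It preserves $(0,\infty)$ and exchanges its ends, so $\zeta'=C/\zeta$.

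**3rd step.** For $\zeta=is$ with $s\neq0$, we have $\ddot y=a\sinh y$. This solution blows up at a finite time $t_*(|s|)$, which is nonincreasing in $|s|$ by comparison. As $\zeta\to is$ in $\mathbf H$, we have $x(t,\zeta)\to0$ for $t<t_*$.

We claim that $T(\zeta)\to t_*$. Given $\delta>0$, choose $t_0<t_*$ so close to $t_*$ that the inequality $\frac{d^2}{dt^2}|y|\ge\frac12(\inf a)\sinh|y|$, with data near those at $t_0$, forces blow-up before $t_0+\delta$. For $\zeta$ near $is$ we have $x(t_0)<\pi/6$, and the inequality holds as long as $x\le\pi/3$. The solution is global, so $x$ reaches $\pi/3$ before $t_0+\delta$. By convexity it reaches $\pi$ before $t_0+5\delta$. This proves the claim.

Now reverse time and use $\zeta'\to C/(is)$. It follows that $t_*$ is also the backward blow-up time of the solution with parameter $C/(is)$. Hence $x(t,\zeta)\to2\pi$ for $t>t_*$.

**4th step.** For all but countably many $t$, the equation $t_*(|s|)=t$ has at most one solution $|s|$. For such $t$, the harmonic function $x(t,\cdot):\mathbf H\to(0,2\pi)$ has boundary values $0$ for $|s|<s_1$ and $2\pi$ for $|s|>s_1$, for some $0<s_1<\infty$. Since $q$ is real for real $\zeta$, this gives $q(t,\zeta)=4\arctan(\zeta/s_1)$. Differentiating at $\zeta=0$ gives $s_1=4/\phi(t)$.

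By continuity, $q=q_0(\sigma(t)+\log(\zeta/4))$ for all $t$ and $\zeta>0$, where $\sigma=\log\phi$. The equation becomes
$$\ddot\sigma\,\dot q_0+\dot\sigma^2\sin q_0=a\sin q_0,$$
with the argument of $q_0$ arbitrary. Taking $q_0=\pi$ gives $\ddot\sigma=0$. Then $a=\dot\sigma^2$ is constant, a contradiction. ∎

**Corollary 3.1.** *For each chain in Proposition 2.1, $G$ is not constant on any segment of direction $\omega$.*

For true chains this follows from Theorem 3.1. For limit chains it follows from the analyticity of $\Gamma$ along these lines and their density.

## 4 Degenerate clusters

In this section and the next we fix a chain and suppose that (a) or (b) holds. We call *moves* the vector $v$ in case (a), and the vectors $v,-v,\xi$ in case (b). Let $\mathcal C$ be the convex cone they generate.

### 4.1 A minimum principle

Let $k\le3$ and let $Q$ be a compact box in the domain of $F^k$. Suppose that, for $A$ in an open set, all minimizers of $F^k(A,\cdot)$ on $Q$ are interior. Let $\mathcal A(A)$ be the minimum value.

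**Lemma 4.1.** *For almost every $A$, the gradient and the Hessian of $\mathcal A$, restricted to $E$, form the jet of a cluster. The same holds for maxima.*

The proof is in the Appendix.

**Lemma 4.2.** *If $\mathcal A(A+w)\ge\mathcal A(A)$ for all small $w\in\mathcal C$, then equality holds for all small $w\in\mathcal C$. The same holds for maxima with the inequality reversed, provided that in case (a) we replace $v$ by $-v$.*

*Proof.* The function $\mathcal A$ is semiconcave. So it is Lipschitz, and the singular part of the distribution $\partial_v^2\mathcal A$ is nonpositive. By Lemma 4.1, $\partial_v\mathcal A\le0$ in case (a), which settles that case.

In case (b), $\partial_v^2\mathcal A+\partial_\xi\mathcal A\le0$ in the sense of distributions. By mollification, $(s,t)\mapsto\mathcal A(A+sv-t\xi)$ is a locally uniform limit of smooth supersolutions of the heat equation. It therefore satisfies the mean value inequality and the strong minimum principle [W]: a minimum over $\{|s|<\delta,\ -\delta<t\le0\}$ attained at $(0,0)$ makes it constant there. For maxima, apply the same argument to the negative of the value. ∎

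### 4.2 Minimizers with zero jump

**Lemma 4.3.** *There are a nonempty open set $U\subset\mathbf T^n$, a compact interval $Y$ and $L'>0$ with the following property. Let $k\le3$, $t_{i+1}-t_i\ge L'$, and $A+(i-1)\Lambda+\omega t_i\in U$ for all $i$. Then every minimizer of $F^k(A,\cdot)$ on $\prod_i(t_i+Y)$ is interior and satisfies $\partial_vF^k=0$.*

*Proof.* **1st step: lifts.** Let $Z^-$ and $Z^+$ be the sets where $G$ attains its minimum and its maximum. A *lift* of $w$ from $z$ is a continuous path $z+sw+\vartheta(s)\omega$, $s\ge0$, with $\vartheta(0)=0$.

By Corollary 3.1, $Z^\pm$ contain no segment of direction $\omega$. By compactness, lifts contained in $Z^\pm$ are therefore equicontinuous. The same holds, in the limit of small steps, for discrete chains of points $z+s_iw+\vartheta_i\omega\in Z^\pm$ with $s_i$ increasing.

Let $z\in Z^-$ and let $w$ be a move. Apply Lemma 4.2 with $k=1$ on an arbitrarily short interval around $0$ whose ends are not minima. We obtain points $z+sw+\vartheta\omega\in Z^-$ with $s>0$ and $|\vartheta|$ arbitrarily small. Since $Z^-$ is closed, chains of such steps reach arbitrarily large $s$. By Ascoli's theorem, every move has a lift in $Z^-$ from every point of $Z^-$.

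In case (b) the same holds for $Z^+$, and we put $Z'=Z^+$. In case (a) it is $-v$ that lifts in $Z^+$. We then let $Z'$ be the set of points from which $v$ has a lift in $Z^+$. This set is closed and contains these lifts. It is nonempty, because it contains the limit points of any lift of $-v$.

**2nd step: a compact space of wells.** Put $\kappa=(\max G-\min G)/4$. Choose $\epsilon$ such that $G<\min G+\kappa$ within distance $\epsilon$ of $Z^-$, and $G>\max G-\kappa$ within distance $3\epsilon$ of $Z^+$. By $(H)$, we can choose $|\chi|<\epsilon$ and $T>0$, with $\omega T$ at distance less than $\epsilon$ from $0\in\mathbf T^n$, such that
$$X=\{(z,\tau)\in Z^-\times[0,T]:\ z+\tau\omega\in Z'+\chi\}$$
is nonempty. The set $X$ is compact, and $\tau\notin\{0,T\}$ on $X$. Lifting $z$ and $z+\tau\omega$ simultaneously, we see that every move has a lift in $X$ from every point.

By equicontinuity, this lifting property passes to decreasing intersections of closed subsets. Zorn's lemma gives a minimal nonempty closed set $X_0\subset X$ that has it.

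**3rd step.** Take $L'>L+T$ so large that $|R|\le\kappa/4$ for gaps at least $L'-T$. Fix $B$ and times $t_i$ with gaps at least $L'$, such that each $B+(i-1)\Lambda+\omega t_i$ is at distance less than $\epsilon$ from $0$. Define a continuous function on $X$ by
$$M(z,\tau)=\min\{F^k(z+B,\theta):\ \theta_i-t_i\in[\tau-T,\tau]\}.$$
Comparing $\theta_i$ with $t_i$ shows that, at a minimizer, each $G$-term is below $\min G+2\kappa$. At the ends of its interval, each $G$-term exceeds $\max G-\kappa$. So minimizers are interior, and the minimum is unchanged if the ends move slightly.

Let $\mathcal A$ be the minimum over the fixed box belonging to $(z,\tau)$. Recall that translating $A$ along $\omega$ amounts to translating all the $\theta_i$. Hence, after short lifts from $(z,\tau)$ with total displacement $w\in\mathcal C$, the value of $M$ is $\mathcal A(z+B+w)$.

Let $(z,\tau)$ minimize $M$ on $X_0$. Every small $w\in\mathcal C$ is reached by at most two short lifts in $X_0$, so Lemma 4.2 applies. It shows that $M$ stays minimal along lifts in $X_0$, first for small $s$ and then, by closedness, for all $s$. By minimality of $X_0$, the function $M$ is constant on $X_0$.

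Now fix any $(z,\tau)\in X_0$. Let $U$ be the open $\epsilon$-ball around $z$, and $Y=[\tau-T,\tau]$. We have shown that $\mathcal A(A+sv)=\mathcal A(A)$ for small $s\ge0$, for every $A=z+B$ allowed in the statement. These $A$ form an open set, so $\mathcal A$ is locally constant along $v$. If $\theta$ is a minimizer, then $s\mapsto F^k(A+sv,\theta)$ has a local minimum at $0$. Thus $\partial_vF^k=0$. ∎

## 5 Rigidity

### 5.1 Local integrals

**Lemma 5.1.** *For $0<\mu\le\mu_0$ there are real functions $\mathbf j(\varphi,q,p)$ and $u(\varphi,q,p)$, holomorphic in $(q,p)$ near $\{q=0,\ p\ge0\}$, and $g(\varphi,j)$, holomorphic in $j$ near $[0,\infty)$, all continuous in $\varphi$, with the following properties.*

*(i) As long as a solution stays in this domain, the quantities*
$$\mathbf j\qquad\text{and}\qquad\mathbf i=v\cdot I-u+\int_0^tg(A+\omega s,\mathbf j)\,ds$$
*are constant.*

*(ii) $u(\varphi,0,0)=g(\varphi,0)=0$. Near the origin, $\mathbf j$ vanishes exactly on the local stable and unstable manifolds, and $d\mathbf j\ne0$ on them except at the origin.*

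*(iii) For $q=0$, $p/P\in[\frac12,2]$ and $P\to\infty$,*
$$\mathbf j=\frac{4p}{\pi}\Big(\log2p-1-\frac12\log a\Big)+O(P^{1/2}),\qquad u=O(P\log P),$$
$$g(\varphi,\mathbf j)=\frac{p^2}{2\log P}\big(\partial_v\log a+o(1)\big).$$
*These estimates hold with all derivatives in $\varphi$ and $p/P$.*

The proof is in the Appendix. We extend the functions $2\pi$-periodically in $q$.

Consider a true chain and fix a base point $A$. A *bump* is a solution crossing $q=\pi$, described by the crossing time $\theta$ and velocity $p$. We give the set of bumps the analytic structure of the initial data $(q,p)$ at a fixed time.

Let $\Omega$ consist of the region $p>\max(p_u,p_s)$ together with small balls around the homoclinic points $p=p_u=p_s$. This set is connected. A bump in $\Omega$ passes through the domain of Lemma 5.1 near $q=0$ before the crossing, and near $q=2\pi$ after it. Denote the two pairs of constants by $(\mathbf j,\mathbf i)$ and $(\mathbf j',\mathbf i')$, and put $D=\mathbf i'-\mathbf i$. Then $\mathbf j,\mathbf j',D$ are analytic on $\Omega$.

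For a limit chain, let $\Omega=\{(\theta,y)\}=\mathbf R^2$ and
$$\mathbf j=y,\qquad\mathbf j'=y-\partial_\omega G(A+\omega\theta),\qquad D=\partial_vG(A+\omega\theta).$$
The $i$-th bump of a critical point of $F^k$ has base $A+(i-1)\Lambda$, with $y=e^{\theta_{i-1}-\theta_i}$ for $i>1$ and $y=0$ for $i=1$. The homoclinic points are those where $\mathbf j=\mathbf j'=0$.

In both cases the following hold.

- **(B1)** The bumps $z_1,\dots,z_k$ of a critical point of $F^k$ with large gaps satisfy $\mathbf j(z_1)=\mathbf j'(z_k)=0$ and $\sum_iD(z_i)=\partial_vF^k$. The numbers $\mathbf j'(z_i)=\mathbf j(z_{i+1})$ are nonzero and $O(e^{-c(\theta_{i+1}-\theta_i)})$.
- **(B2)** Near a homoclinic point, $\{\mathbf j=0\}$ and $\{\mathbf j'=0\}$ are regular curves parametrized by $\theta$. On each of them, the other function is a nonvanishing multiple of $\partial_\omega G$.
- **(B3)** In coordinates centred at a homoclinic point with time $\theta$, the three functions are holomorphic on a ball of uniform radius. There $\mathbf j$ and $\mathbf j'$ depend only on the phase of that point, and continuously so, while $D=O(1+|\theta|)$.

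For true chains these follow from Section 2.1 and Lemma 5.1(i)–(ii). For limit chains they follow from the formulas.

### 5.2 A functional equation

**Lemma 5.2.** *On some nonempty open subset of $\Omega$ we have $D=\Psi_1(\mathbf j)+\Psi_2(\mathbf j')$, with $\Psi_1,\Psi_2$ analytic and possibly complex valued.*

*Proof.* **1st step: uniform wells.** For $\varphi\in U$, the function $\theta\mapsto G(\varphi+\omega\theta)$ has finitely many minimizers on $Y$, each of finite order (see the proof of Lemma 4.1). By Rolle's theorem, the sum of their orders is upper semicontinuous in $\varphi$. On the open set where this sum is least, the number of minimizers is lower semicontinuous. Where this number is greatest, the minimizers are locally continuous and have constant orders.

Fix a small closed ball $U'$ in this last set. Let $r$ be the product of the odd orders of vanishing of $\partial_\omega G$ at the leftmost and the rightmost minimizer.

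Call $t$ a *site* of the base $A$ if $A+\omega t\in U'$. Every base has sites tending to $\pm\infty$. Near the leftmost minimizer of a site, consider $D$ on the curve $\mathbf j=0$. By (B2) and (B3) it is a holomorphic function $D_t^+(\alpha)$ of $\alpha=(\mathbf j')^{1/r}$, where we take real roots at real points. It is defined on a disc of uniform radius and bounded by $C(1+|t|)$. Similarly, near the rightmost minimizer, $D$ on $\mathbf j'=0$ is a function $D_t^-(\alpha)$ of $\alpha=\mathbf j^{1/r}$.

Consider a minimizer from Lemma 4.3 at sites with large gaps. Each of its $G$-terms is nearly minimal. Since $\partial_\theta R>0$, the first bump cannot lie to the right of the leftmost minimizer of its site. It is therefore close to that minimizer, uniformly on $U'$. Likewise the last bump is close to the rightmost minimizer of its site.

**2nd step: two bumps.** Let $t\ll0$ be a site of $A$ and $t'\gg0$ a site of $A+\Lambda$. Lemma 4.3 and (B1) give
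$$D_t^+(\alpha_{tt'})+D_{t'}^-(\alpha_{tt'})=0,\qquad0<|\alpha_{tt'}|\le Ce^{-c(t'-t)/r}.$$
Let $d^\pm_{t,m}$ be the Taylor coefficients of $D_t^\pm$. Suppose that $d^+_{t,m'}+d^-_{t',m'}=0$ for all $m'<m$ and all such $t,t'$. Dividing by $\alpha_{tt'}^m$ gives
$$|d^+_{t,m}+d^-_{t',m}|\le C_m(|t|+|t'|)\,e^{-c(t'-t)/r}.$$
Letting $t'\to+\infty$ shows that $d^+_{t,m}$ does not depend on $t$. Letting $t\to-\infty$ then gives $d^-_{t',m}=-d^+_{t,m}$.

By induction, for every base, $D_t^+$ is independent of the site $t\ll0$, and $D_t^-$ is independent of the site $t\gg0$. Call these functions $\psi_1$ for the base $A$ and $\psi_2$ for the base $A+2\Lambda$.

**3rd step: three bumps.** Fix a site $t_2$ of $A+\Lambda$, and let $z_*$ be the homoclinic point at its rightmost minimizer. The function
$$\mathcal N=\prod_{\alpha^r=\mathbf j,\ \alpha'^r=\mathbf j'}\big(D+\psi_1(\alpha)+\psi_2(\alpha')\big)$$
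is holomorphic near $z_*$. Take a three-bump minimizer at sites $t_1\ll t_2\ll t_3$, and let $z(t_1,t_3)$ be its middle bump. By Lemma 4.3 and (B1), $\mathcal N$ vanishes at this point whenever it is near $z_*$, and $\mathbf j'\ne0$ there.

As $t_3\to\infty$ along a subsequence, $z(t_1,t_3)$ tends to the last bump $z(t_1)$ of a two-bump minimizer. At that point $\mathbf j'=0$ and $\mathbf j\ne0$. Moreover $z(t_1)\to z_*$ as $t_1\to-\infty$.

If $\mathcal N\not\equiv0$, write $\mathcal N=(\mathbf j')^m\mathcal N_1$, with $\mathcal N_1$ not identically zero on the curve $\mathbf j'=0$. Then $\mathcal N_1$ vanishes at the points $z(t_1,t_3)$, hence at the points $z(t_1)\ne z_*$. These accumulate at $z_*$ on that curve, a contradiction.

Thus $\mathcal N\equiv0$. Near a real point where $\mathbf j\mathbf j'\ne0$, one of its factors vanishes identically. ∎

### 5.3 Analytic continuation to fast rotations

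*Proof of Proposition 2.1.* Fix an analytic area form on $\Omega$, and let $P_1,P_2$ be the densities of $dD\wedge d\mathbf j$ and $d\mathbf j'\wedge d\mathbf j$. On the open set of Lemma 5.2 we have $P_1=\Psi_2'(\mathbf j')P_2$, and therefore
$$(P_2\,dP_1-P_1\,dP_2)\wedge d\mathbf j'=0 .$$
This identity is analytic, so it holds on all of $\Omega$. Consider a connected regular arc of a level set of $\mathbf j'$ on which $P_2\not\equiv0$. The ratio $P_1/P_2$ is constant on a subarc. By analyticity there is a constant $\lambda$ such that, on the whole arc,
$$dD\wedge d\mathbf j=\lambda\,d(\mathbf j'-\mathbf j)\wedge d\mathbf j.\tag{5.1}$$

For a limit chain, (5.1) says that $\partial_\omega(\partial_v+\lambda\partial_\omega)\Gamma=0$ on a line of direction $\omega$. By density this holds on $\mathbf T^n$.

For a true chain, let $\theta$ range over a compact interval, and let $p/P$ stay near $1$ with $P\to\infty$. All estimates below hold in $C^1$ with respect to $(\theta,p/P)$. The bump crosses $0$ and $2\pi$ at times $t_\mp=\theta\mp\pi/p+O(P^{-3})$, with velocities $p_\mp=p+O(P^{-1})$. Between these times, $v\cdot I$ and the energy of the pendulum change by $O(P^{-1})$. Hence $p_+-p_-=O(P^{-2})$. Lemma 5.1(iii) gives
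$$\mathbf j=\frac{4P\log P}{\pi}\Big(\frac pP+o(1)\Big),\qquad\mathbf j'-\mathbf j=-4\,\partial_\omega\log a(A+\omega\theta)+o(1).$$
It also shows that $u$ changes by $O(\log P)$ and that $\partial_jg=O(P/\log^2P)$. Therefore
$$D=\int_{t_-}^{t_+}g(A+\omega s,\mathbf j')\,ds+O\Big(\frac{P}{\log^2P}\Big)=\frac{\pi p}{\log P}\big(\partial_v\log a(A+\omega\theta)+o(1)\big).$$

Take the interval to contain a point $\theta_0$ where $\partial_\omega^2\log a\ne0$. The level set of $\mathbf j'$ through $(\theta_0,P)$ is a graph over the interval, with $p/P\to1$, and $P_2\ne0$ at $\theta_0$. After rescaling, (5.1) becomes
$$\partial_\omega\partial_v\log a+o(1)=-\lambda_P\big(\partial_\omega^2\log a+o(1)\big),$$
where $\lambda_P$ does not depend on $\theta$. Evaluating at $\theta_0$ shows that $\lambda_P$ converges, to a limit $\lambda$ independent of the interval. Hence $\partial_\omega(\partial_v+\lambda\partial_\omega)\log a=0$ on the whole line, and so on $\mathbf T^n$.

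In both cases, $(H)$ allows us to remove the outer derivative $\partial_\omega$. Thus $\Gamma$ or $\log a$, and hence $f$, is invariant in the direction $v+\lambda\omega$. This means that $v+\lambda\omega\perp V$. Since $v\in V\cap\omega^\perp$, we get $|v|^2=0$, a contradiction. ∎

## 6 Three time scales

Let $\omega=(\varepsilon^{-1/2},\varepsilon^{\gamma}\beta)$, with $\beta\in\mathbf R^{n-1}$ and $\gamma\ge0$. Theorem 2.1 has the following immediate consequence.

**Theorem 6.1.** *Suppose that the harmonics of $f$ span $\mathbf R^n$. For every $0<\mu\le\mu_0$ and every $\varepsilon>0$ for which $\omega$ is nonresonant, any two tori with the same energy are connected by a heteroclinic orbit.*

In [BB1, Theorem 5.2] this conclusion requires $\mu\varepsilon^{-3/2}$ to be small, $\omega$ to be Diophantine, and nondegeneracy of the harmonics of $f$ of order $0$ and $1$ in the fast angle.

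**Remark 6.1.** The constant in (1.2) comes from compactness. We obtain no explicit dependence on $\varepsilon$, so the quantitative bounds of [BB1, BB2] keep their value in their range. We prove no lower bound for $T_d$ beyond the trivial one of order $|I_0'-I_0|/\mu$. We do not treat the general perturbations $f(\varphi,q)$ of [BB1, Section 3]. Finally, Theorem 3.1 suggests that the connections exist whenever $\mu\ne0$ and $1-\mu f>0$, but the reduction and Lemma 5.1 use $\mu\le\mu_0$.

## 7 Appendix

*Proof of Lemma 4.1.* By the last property in (2.3), near a critical point the first $k-1$ equations $\partial_{\theta_i}F^k=0$ determine $\theta_2,\dots,\theta_k$ as smooth functions of $(A,\theta_1)$. The last equation becomes $\Delta(A,\theta_1)=0$.

For fixed $A$, the function $\Delta$ vanishes either to finite order or identically. For limit chains this is analyticity in $\theta$. For true chains, $\Delta=0$ says that the solution $q(\cdot,\zeta)$ of Section 3 lies on the stable manifold of $2\pi k$. Up to a smooth nonvanishing factor and the smooth change of variable $\theta_1\leftrightarrow\zeta$, the function $\Delta$ is then analytic.

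The minimizers near which $\Delta$ vanishes identically form a compact set. Each lies on a curve of such minimizers, so the projection of this set to the $\theta_1$-axis is open. The set is therefore empty, and every minimizer is an isolated critical point of some finite order $r$.

Near such a point, the minimizers of order $r$ lie on the smooth graph $\theta_1=\vartheta(A)$ defined by $\partial_{\theta_1}^{r-1}\Delta=0$. Hence the parameter set is covered by countably many measurable sets $S$, each with a smooth map $\hat\theta(A)$ that is a minimizer of order $r$ for $A\in S$.

Almost everywhere on $S$ we have $\nabla\mathcal A(A)=\nabla_AF^k(A,\hat\theta(A))$. By Alexandrov's theorem, the derivatives of the two sides also agree at almost every density point $A_0$ of $S$.

The smooth functions $\partial_{\theta_1}^i\Delta(A,\vartheta(A))$, $i<r$, vanish on $S$, so they vanish to infinite order at $A_0$. By Taylor's formula, every nearby zero of $\Delta$ satisfies $\theta_1-\vartheta(A)=o(|A-A_0|)$. Thus $(A_0,\hat\theta(A_0))$ is a cluster with the stated jet. Maxima are treated in the same way. ∎

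*Proof of Lemma 5.1.* **1st step: coordinates along the imaginary period.** Consider the unperturbed solution of energy $e>0$ with $q(0)=0$ and $\dot q(0)=\sqrt{2e}$. In imaginary time, $q=iy$ solves $y''=-\sinh y$. Its period is $2\pi J'(e)$, where
$$J'(e)=\frac1{2\pi}\int_0^{2\pi}\Big(1+\frac e2\sin^2s\Big)^{-1/2}ds,\qquad J(0)=0 .$$
Put $\nu=1/J'(e)$ and $w=\nu t$. Then $(J,w)$ are canonical coordinates near $\operatorname{Re}w=0$. In them the Hamiltonian of the forced pendulum is
$$\mathcal K=e(J)+\mu f(\varphi)W(J,w),\qquad W=1-\cos q,$$
and $W$ is $i\pi$-periodic in $w$. For $K=\sum K_{m,l}e^{im\cdot\varphi+2lw}$ we use the algebra norm $\|K\|=\sum|K_{m,l}|e^{2\sigma|l|}$.

Let $\mathcal D=\{0<|j|<r\}\cup\{j\neq0:|\arg j|<r\}$. We claim that there are absolute constants $r,c,C$, and widths $\sigma(j)$ locally bounded below, such that for $j\in\mathcal D$ and $|J-j|\le c|j|$ the functions $e,W$ are holomorphic and
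$$|e(J)|+\|W(J,\cdot)\|\le C|j\nu(j)|,\qquad\operatorname{Re}\nu(j)\ge\tfrac12|\nu(j)|.\tag{7.1}$$

For small complex $j$ we take $\sigma=1$. Indeed $(q,p)/\sqrt{2e}$ is holomorphic in $e$ near $0$, and equals $(\sinh w,\cosh w)$ at $e=0$. For $j$ near a compact subset of $(0,\infty)$, the claim follows from compactness.

For large $j$, put $p=\sqrt{2e}$. The classical asymptotics of the complete elliptic integral, valid in a sector, give
$$J=\frac{4p}\pi(\log2p-1)+O(1),\qquad\nu\sim\frac{\pi p}{4\log p},\qquad j\nu(j)\sim p^2.\tag{7.2}$$
In particular $e(J)$ is holomorphic on the required discs.

The function $W$ is elliptic in $w$, with periods $i\pi$ and $2\varkappa$. Here $2\varkappa/\nu\sim2\pi/p$ is the time of one rotation. It has one pole per cell, at $\varkappa+i\pi/2$, with principal part $-2\nu^2(w-\varkappa-i\pi/2)^{-2}$. So $W$ differs by a constant from $2\nu^2\sum_l\operatorname{sech}^2(w-(2l+1)\varkappa)$. Since $W=0$ at $w=0$,
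$$W=8\nu^2\sum_{l\ge1}(-1)^{l-1}\,l\,\frac{\cosh2lw-1}{\sinh2l\varkappa}.$$
On our discs $|\arg\varkappa|\le\pi/4$ and $\varkappa$ varies by a bounded factor. With $\sigma$ a small multiple of $|\varkappa|$, we get $\|W\|\le C|\nu/\varkappa|^2\le C|p|^2$. This proves (7.1).

**2nd step: the Hamilton–Jacobi equation.** For $j\in\mathcal D$ we solve
$$\partial_\omega S+\mathcal K(\varphi,j+\partial_wS,w)=h(\varphi,j),\tag{7.3}$$
with $S$ of zero mean in $w$. For $K=\partial_wS$ and $\nu=\nu(j)$, this reads $K=-\mathcal MN(K)$, where
$$N(K)=e(j+K)-e(j)-\nu K+\mu fW(j+K,w).$$
The operator $\mathcal M$ annihilates the modes $l=0$ and multiplies the others by $2l/(2l\nu+i\,m\cdot\omega)$. The function $h$ is $e(j)$ plus the $w$-mean of $N(K)$.

There are no small divisors: $\|\mathcal M\|\le2/|\nu|$ for every $\omega$. By (7.1) and Cauchy's inequalities, on the ball $\|K\|\le\delta|j|$ we have
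$$\|N(K)\|\le C|j\nu|(\delta^2+\mu),\qquad\operatorname{Lip}N\le C|\nu|(\delta+\mu).$$
For absolute $\delta$ and $\mu_0$, the contraction theorem gives a unique solution. It is holomorphic in $j$, real for real arguments, and satisfies $\|K\|\le C\mu|j|$ and $|h|\le C|j\nu|$.

The solution depends analytically on $f$ in the algebra and commutes with translations of $\varphi$. Since $f\in C^\infty$, all $\varphi$-derivatives of $K$ and $S$ are $O(|j|)$, and those of $h$ are $O(|j\nu|)$.

As $|\partial_jK|\le C\mu$ on a slightly smaller domain, we can solve $J=j+K(\varphi,w;j)$ for $j=\mathbf j(\varphi,q,p)=J(1+O(\mu))$. By (7.3) the graphs $J=j+K$ are invariant, so $\mathbf j$ is a first integral. Put $u=\partial_vS$, evaluated at $j=\mathbf j$, and $g=\partial_vh$. Applying $\partial_v$ to (7.3) gives, along solutions,
$$\dot u=g-\partial_v\mathcal K=g+v\cdot\dot I.\tag{7.4}$$
This proves (i) away from the origin. Since $g=O(j)$, the function $g$ extends holomorphically to $j=0$ and vanishes there.

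**3rd step: the saddle.** Near the origin of $\mathbf C^2$, the functions $\mathbf j$ and $u$ are so far defined on a neighbourhood of the punctured cone $|p+q|=|p-q|$. There $|\mathbf j|\asymp|z|^2$ and $u=O(|z|^2)$, where $z=(q,p)$.

Apply the usual cone estimates to
$$\tfrac{d}{dt}(p\pm q)=\pm(p\pm q)+O\big((\mu+|z|^2)|z|\big).$$
They show that the orbit of a small point $z$, not on the local stable or unstable manifold, crosses the cone once and transversally, at a point $z_0$. The norm decreases exponentially from $z$ to $z_0$, and the passage takes time $O(|\log|z_0||)$.

Extend $\mathbf j$ as a first integral, and extend $u$ by (7.4). Both extensions are holomorphic. Since $g=O(|z_0|^2)$ and $\partial_v\mathcal K=O(|z|^2)$, both are bounded and tend to $0$ at the origin. By Riemann's theorem they extend across the two manifolds, and by Cauchy's formula they remain continuous in $\varphi$.

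The function $\mathbf j$ vanishes exactly on these two curves, and has order exactly two at the origin. It therefore vanishes simply on each. This proves (ii).

**4th step: large energies.** Let $K^0,h^0$ be the solution of the second step with $\omega$ replaced by $0$. The two multipliers differ by at most $|m\cdot\omega|/|\nu|^2$. Hence
$$\|K-K^0\|\le C|\nu|^{-2}\|\partial_\omega N(K)\|=O(|j/\nu|)=O(\log^2P).$$
Interpolate this with the bounds $O(P\log P)$ on all $\varphi$-derivatives, and use Cauchy's inequalities in $j$. We obtain $K-K^0=O(P^{1/2})$ and $h-h^0=O(P^{3/2})$, with all derivatives in $\varphi$ and $j/(P\log P)$.

For $\omega=0$, the graph $J=j+K^0$ is the cycle of energy $h^0$ and action $j$ of the pendulum with frozen coefficient $a$. By scaling, $j=\sqrt a\,J(h^0/a)$. At $q=0$ we have $h^0=p^2/2$, so (7.2) gives the formula for $\mathbf j$.

Differentiating $j=\sqrt a\,J(h^0/a)$ along $v$ at fixed $j$, and using (7.2), gives
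$$\partial_vh^0=\frac{p^2}{2\log P}\big(\partial_v\log a+o(1)\big).$$
This is the formula for $g$. Finally $u=O(|j|)=O(P\log P)$, which proves (iii). ∎
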